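\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{exe}{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mc}{\mathcal}

\begin{document}
\title{On Specializations of Products of Cremona Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension at least three Noether's theorem fails even up to specialization: compositions and specializations of de Jonqui\`eres maps and of maps of bounded degree never exhaust the Cremona group. In dimension three these maps do not generate a dense subgroup. The obstruction comes from del Pezzo fibrations of degree one, which we follow through a degeneration by the minimal model program.
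\end{abstract}
\maketitle

\section{Introduction}

Let $\Cr_n$ be the group of birational transformations of the complex projective space $\PP^n$. By Noether and Castelnuovo, $\Cr_2$ is generated by the linear maps and the standard transformation. For $n\ge3$ no set of bounded degree generates $\Cr_n$ (Hudson \cite{Hu}, Pan \cite{Pa}). Neither do the linear maps together with the \emph{de Jonqui\`eres maps}, those which permute the lines through a point (Blanc, Lamy and Zimmermann \cite{BLZ}; see also \cite{BY}, \cite{LS}).

Cremona transformations also arise from one another by \emph{specialization} \cite{ST}. For instance, Gonzalez-Sprinberg and Pan \cite{GSP} study the \emph{determinantal} transformations, given by the maximal minors of an $(n+1)\times n$ matrix of linear forms, by specializing them to the standard one. One may therefore ask whether Noether's theorem holds in higher dimension once specializations are allowed. The known obstructions do not answer this. That of Hudson and Pan disappears in the limit (Example~\ref{ex1}). The later ones are group homomorphisms, and every non-trivial normal subgroup of $\Cr_n$ is dense \cite{BZ}.

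A \emph{family} $(f_t)_{t\in T}$ is a birational self-map of $\PP^n\times T$ over $T$ which induces an isomorphism between two open sets surjecting onto $T$. A subset $\Sigma\subset\Cr_n$ is \emph{stable under specialization} if, whenever it contains the very general member of a family with $T$ irreducible, it contains every member. It is \emph{Zariski closed} if $\{t: f_t\in\Sigma\}$ is closed for every family; it is then also closed in the Euclidean topology of \cite{BF}.

We prove the following.

\begin{teo}\label{t1}
Let $n\ge3$. The group $\Cr_n$ is the union of a sequence of proper subgroups $G_0\subset G_1\subset\cdots$ such that:

(i) each $G_N$ is stable under specialization;

(ii) $G_0$ contains all linear, de Jonqui\`eres and determinantal transformations;

(iii) for every $d$, some $G_N$ contains all transformations of degree at most $d$.
\end{teo}

\begin{teo}\label{t2}
For $n=3$ the subgroups $G_N$ are Zariski closed.
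\end{teo}

\begin{cor}\label{c3}
For all $n\ge3$ and $d$, some element of $\Cr_n$ cannot be obtained from the de Jonqui\`eres maps and the maps of degree at most $d$ by any succession of compositions, inversions and specializations. For $n=3$ the subgroup generated by these maps is dense neither in the Zariski nor in the Euclidean topology. In particular, no finite or compact subset of $\Cr_3$ generates a dense subgroup.
\end{cor}

For $n\ge4$ we do not know whether the $G_N$ are Zariski closed.

The elements that we find outside $G_N$ are Bertini involutions of fibrations in del Pezzo surfaces of degree one. Such a fibration divides the linear systems on $\PP^n$ into two sides, and $G_N$ consists of the maps which do not change side for any fibration of height greater than $N$. Bertini involutions were used to construct quotients of Cremona groups in \cite{LZ} and \cite{BY}. The two-parameter family of minimal models in Section~4 is borrowed from the proof of the Sarkisov program in \cite{HM}. The new points are the height and the behaviour of these fibrations in a degeneration.

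\section{Complements and heights}

Fix $n\ge3$, put $k=n-2$, and let $L$ be a function field of dimension $n$ over $\CC$. A \emph{model} is a normal projective variety with function field $L$. Divisors have rational coefficients, and $\QQ$-Cartier divisors are identified with their pullbacks. We put $\vol_k(D)=\limsup k!\,h^0(jD)/j^k$. An \emph{$r$-form} $\omega$ is a non-zero rational section of $rK$. It has an order $v(\omega)$ along each divisorial valuation $v$, and a log discrepancy $a_\omega(v)=1+v(\omega)/r$. A contraction $X\to Z$ is \emph{of Fano type} if $K_X+\Delta\sim_\QQ0$ over $Z$ for some klt pair $(X,\Delta)$ with $\Delta$ big over $Z$.

All our notions are invariant under automorphisms of $\CC$. We use freely that the very general members of a family are conjugate to one another and to the geometric generic member. Besides inversion of adjunction \cite{Kaw} and semistable reduction \cite[Thm.~7.17]{KM}, we need two results.

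\medskip
(A) \cite[Thm.~1.2, Cor.~1.1.5, Cor.~3.9.2]{BCHM}. Let $W$ be smooth, and projective over a point or an affine curve. Let $\Delta_u$ depend affinely on $u$ in a rational polytope, with $\Delta_u$ big and $(W,\Delta_u)$ klt. The set where $D_u=K_W+\Delta_u$ is pseudo-effective is a finite union of rational cells. Each open cell has a $\QQ$-factorial minimal model $X$, obtained by running the minimal model program; the divisors contracted are those in the stable base locus. For $u$ in the closed cell, the image of $D_u$ on $X$ is semiample, and on a common resolution
\[D_u=P_u+E_u,\]
where $P_u$ is the pullback of this image and $E_u\ge0$ is exceptional over $X$. The class $P_u$ is continuous and piecewise affine in $u$, and the $P_u$ define only finitely many contractions.

\medskip
(B) \cite[Thm.~1.1]{Bi}. There is an integer $m=m(n)\ge3$ such that $|-mK_V|\ne\emptyset$ for every variety $V$ of Fano type with $\dim V\le n$. (The theorem is stated for klt weak Fano varieties. One reduces to that case by running the $(-K)$-minimal model program on a small $\QQ$-factorialization.) We fix this $m$.

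\medskip
A \emph{del Pezzo structure} on $L$ is a smooth del Pezzo surface $Y$ of degree one over a subfield $F$, with $\CC\subset F$ and $F(Y)=L$, such that $Y_{\bar F}$ has no cuspidal anticanonical curve. The field $F$ has transcendence degree $k$ and is algebraically closed in $L$. A divisorial valuation of $L$ is \emph{horizontal} if it is trivial on $F$. Otherwise it is \emph{vertical}, and restricts to a multiple of a divisorial valuation of $F$.

A smooth model $W$ is \emph{adapted} if it has a morphism $\pi:W\to B$ to a smooth model of $F$ whose generic fibre $W_F$ has a birational morphism $q$ to $Y$. For a $\QQ$-Cartier divisor $A$ on any model we put $A_Y=q_*(A|_{W_F})$, with $W$ sufficiently high.

The first assertion of the next lemma is due to Cheltsov \cite{Ch}.

\begin{lem}\label{l4}
Let $\Theta\equiv-K_Y$ be effective. Then $(Y,\Theta)$ is log canonical. Moreover $\operatorname{mult}_p\Theta\le1$ if $p$ is a smooth point of an anticanonical curve.
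\end{lem}
\begin{proof}
Work over $\bar F$. Every point $p$ lies on an anticanonical curve $C$, which is integral and at worst nodal. If $\Theta\ne C$, write $\Theta=aC+(1-a)\Theta'$ with $\Theta'\equiv-K_Y$ effective and not containing $C$. Then $\operatorname{mult}_p\Theta'\le\Theta'\cdot C=1$, and both assertions follow by convexity.
\end{proof}

By inversion of adjunction, if $\mc Y$ is a smooth family of such surfaces over the local ring of a prime divisor, and $\Theta\equiv-K$ is effective and does not contain the closed fibre $Y$, then
\begin{equation}\label{lc}
(\mc Y,\,Y+\Theta)\ \text{ is log canonical.}
\end{equation}

A \emph{complement} is an $r$-form $\omega$ of $L$ which vanishes along no prime divisor of $Y$. Equivalently, $\omega=s^{-1}\otimes\eta$ with $s\in H^0(Y,-rK_Y)$ and $\eta$ an $r$-form of $F$. For a model $X$ put
\[V_j(X,\omega)=\{\phi\in F:\ \phi\,\omega^j\text{ has no pole along a vertical prime divisor of }X\},\]
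\[\vol(X,\omega)=\limsup_j\frac{k!\,\dim V_j(X,\omega)}{(rj)^k},\qquad \vol(\omega)=\inf_X\vol(X,\omega).\]
These spaces decrease when $X$ is blown up.

If $W$ is adapted, choose a smooth model $B'\to B$ on which all vertical prime divisors of $W$ induce divisors. Then
\begin{equation}\label{base}
V_j(W,\omega)=H^0(B',jrD_\omega).
\end{equation}
Here the coefficient of $D_\omega$ along a prime divisor with uniformizer $z$ is the minimum of $v(\omega)/(r\,v(z))$ over the prime divisors $v$ of $W$ above it. For the finitely many divisors of $B'$ with no such $v$, any large coefficient will do.

The \emph{height} of $Y$ is
\[h(Y)=\inf\{\vol(\omega):\ \omega\text{ is a complement and an $m$-form}\}.\]
It is finite. We call $Y$ \emph{positive} if $h(Y)>0$.

\section{Balanced divisors and walls}

In this section $Y$ is positive. A divisor $A$ is \emph{balanced} if $A_Y$ is numerically proportional to $K_Y$. We write $X_\eta$ for the generic fibre of a contraction $X\to Z$.

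\begin{lem}\label{l5}
Let $X$ be a model and $X\to Z$ a contraction of Fano type with $\CC(Z)\subset F$. If every $m$-form without zeros on $X_\eta$ is a complement, then $\CC(Z)=F$.
\end{lem}
\begin{proof}
By (B) there is an $m$-form $\omega$ without zeros on $X_\eta$. A non-zero $\phi\in V_j(X,\omega)$ is a unit along the horizontal divisors, and has no pole along the vertical divisors of $X_\eta$. Hence $\phi\in\CC(Z)$. Since $\vol(X,\omega)>0$ we get $\dim Z=k$, and $\CC(Z)$ is algebraically closed in $L$.
\end{proof}

\begin{lem}\label{l6}
Let $A$ be big and semiample on an adapted model $W$, with $A_Y\equiv-K_Y$. Then $K_W+A$ has Iitaka dimension $k$. No non-zero section of a multiple of $K_W+A$ vanishes along a prime divisor of $Y$.
\end{lem}
\begin{proof}
Over $\bar F$ write $A|_{W_F}=q^*A_Y-\sum m_ie_i$, where the $e_i$ are the total transforms of the points blown up. Since $A$ is nef, $\sum m_i^2\le1$. So $K_W+A$ restricts to $\sum(1-m_i)e_i$, which is effective and exceptional over $Y$.

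Let $J$ be ample on $B$ and put $D_c=K_W+A+c\pi^*J$. It follows that $D_c$ is $\QQ$-effective for large $c$, that its sections vanish along no prime divisor of $Y$, and that their ratios lie in $F$.

Let $c\ge0$ be minimal with $D_c$ pseudo-effective. By (A), $c$ is rational and $D_c$ has a minimal model $X$. Its semiample fibration $X\to Z$ is of Fano type, and $\CC(Z)\subset F$. The prime divisors of $Y$ are not contracted, so Lemma~\ref{l5} gives $\CC(Z)=F$. Thus $P_c$ is the pullback of a big divisor on a model of $F$, and it stays effective after subtracting a small multiple of $J$. Therefore $c=0$.
\end{proof}

In particular:
\begin{equation}\label{nb}
\begin{array}{l}\text{if $A$ is big and semiample, and no $K_W+cA$ with $c>0$}\\ \text{has Iitaka dimension $k$, then $A$ is not balanced.}\end{array}
\end{equation}
Here $W$ may be any smooth model carrying $A$.

\begin{pro}\label{p7}
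Let $X$ be a model and $\rho:X\to Z$ a contraction of Fano type with $\dim Z<n$. Suppose that some big semiample divisor $A$ on $X$ is balanced, and that $\rho^*D$ is balanced for some ample $D$ on $Z$. Then:

(i) $\CC(Z)=F$;

(ii) if $\Delta\ge0$ and $K_{X_\eta}+\Delta\sim_\QQ0$, then $(X_\eta,\Delta)$ is log canonical;

(iii) if $K_{X_\eta}^2\ge1$, then $X_\eta=Y$.
\end{pro}
\begin{proof}
Let $p:W\to X$ be birational with $W$ adapted. Scale $A$ so that $A_Y\equiv-K_Y$, and write $(\rho^*D)_Y\equiv-\nu K_Y$, with $\nu\ge0$. By Lemma~\ref{l6},
\[K_W+(\rho^*D+\epsilon A)/(\nu+\epsilon)\]
is $\QQ$-effective for all rational $\epsilon>0$. If $\nu>0$, the limit $K_W+\rho^*D/\nu$ is pseudo-effective. This is impossible, because the general fibre of $\rho$ is uniruled. So $\nu=0$. The nef divisor $\rho^*D$ is then numerically trivial on $W_F$, that is, $\CC(Z)\subset F$.

Let $\Delta\ge0$ be any divisor on $X_\eta$ with $K_{X_\eta}+\Delta$ $\QQ$-Cartier. Over the generic point of $Z$ write $K_W+\Delta_W=p^*(K_{X_\eta}+\Delta)$. By Lemma~\ref{l6} there is an effective $M\sim_\QQ K_W+A$, and it contains no prime divisor of $Y$. Now
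\[M+\Delta_W=p^*(p_*M+\Delta)\ge0.\]
Hence the image $\Delta_Y$ of $\Delta_W$ on $Y$ is effective.

Applied to the polar divisor of a form without zeros on $X_\eta$, this verifies the hypothesis of Lemma~\ref{l5}, and (i) follows. In (ii), the pair $(X_\eta,\Delta)$ is crepant to $(Y,\Delta_Y)$, so Lemma~\ref{l4} applies.

For (iii) take $\Delta=0$ and put $M'=-p^*K_{X_\eta}$. Then $q_*M'=-K_Y-\Delta_Y$ is $\QQ$-effective, so its anticanonical degree lies in $[0,1]$. By the Hodge index theorem,
\[1\le M'^2\le(q_*M')^2\le(-K_Y\cdot q_*M')^2\le1.\]
Equality forces $\Delta_Y=0$ and $p^*K_{X_\eta}=q^*K_Y$. As $-K_Y$ is ample, $X_\eta\to Y$ is a crepant morphism. As $Y$ is smooth, it is an isomorphism.
\end{proof}

Now let $L=\CC(\PP^n)$, and let $H$ be the class of a hyperplane. A \emph{wall} is a positive del Pezzo structure $Y$ on $L$ whose Picard group has rank two. Choose a generator $\xi$ of $K_Y^\perp$ and put
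\[\lambda_Y(A)=A_Y\cdot\xi.\]
Then $A$ is balanced if and only if $\lambda_Y(A)=0$. By (\ref{nb}), $\lambda_Y(f^*H)\ne0$ for every $f\in\Cr_n$. We say that $f$ \emph{crosses} $Y$ if $\lambda_Y(H)$ and $\lambda_Y(f^*H)$ have opposite signs, and we define
\[G_N=\{f\in\Cr_n:\ f\text{ crosses no wall $Y$ with }h(Y)>N\}.\]
Lying on the same side of all these walls is a $\Cr_n$-invariant equivalence relation on divisors. The set $G_N$ is the stabilizer of the equivalence class of $H$, so it is a subgroup. It contains the linear maps.

\begin{pro}\label{p8}
A de Jonqui\`eres map $f$ crosses no wall.
\end{pro}
\begin{proof}
Let $f$ permute the lines through $p$, let $M$ be the class of the hyperplanes through $p$, and let $Y$ be a wall. On the blow-up of $p$, every divisor has Iitaka dimension $-\infty$, $0$, $n-1$ or $n$. By (\ref{nb}), $H+bM$ and $f^*(H+bM)$ are not balanced for any $b\ge0$. So it suffices to show that, for large $b$, no divisor $A$ on the segment joining them is balanced.

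Both $M$ and $f^*M$ define the projection from $p$, which does not contract $Y$ since $n-1>k$. Thus $A_Y\equiv-\nu K_Y$ would imply $\nu\ge b\nu_0$, with $\nu_0>0$ independent of $A$ and $b$. On a general line through $p$ the divisor $K_W+A/\nu$ has degree $-2+1/\nu$. This is negative for large $b$, contrary to Lemma~\ref{l6}.
\end{proof}

\section{Specialization of walls}

Let $T$ be a smooth affine curve, and let $0\in T$ be the zero divisor of a function $t$. We shrink $T$ and make finite base changes when needed.

Suppose that $\mc W\to T$ is semistable, that $\mc W_0+\Delta$ has simple normal crossings, and that $\Delta$ is big with coefficients in $(0,1)$. Since $\mc W_0\sim0$, the minimal model program for $K_{\mc W}+\Delta$ is also one for the dlt pair $(\mc W,\mc W_0+\Delta)$. Hence, on the resulting model $\mc X$, the pair $(\mc X,\mc X_0)$ is dlt. In particular the components of $\mc X_0$ are normal, and adjunction applies to them.

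We first show that the height can only drop under specialization. Let $\mc F$ be a function field of dimension $k$ over $\CC(T)$, in which $\CC(T)$ is algebraically closed. Let $\mc O\subset\mc F$ be a divisorial valuation ring with uniformizer $t$ and residue field $F$. Let $\mc Y\to\operatorname{Spec}\mc O$ be a smooth family of del Pezzo surfaces whose closed fibre $Y$ is a del Pezzo structure. Spreading out gives a del Pezzo structure $Y_\tau$ for general $\tau\in T$.

\begin{pro}\label{p9}
If $Y$ is positive, then $h(Y_\tau)\ge h(Y)$ for very general $\tau$.
\end{pro}
\begin{proof}
Take an $m$-form which is a complement of $Y_\tau$, and a model of the function field of $Y_\tau$. After a finite base change both come from the total space. So we have an $m$-form $\omega$ on $\mc Y$. Multiplying it by an element of $\mc F$, we may assume that $\omega/dt^m$ restricts to a complement $\omega_0$ of $Y$.

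Since $-mK_Y$ is very ample, $\mc Y$ extends to a projective model over $T$ with a very ample divisor $A$ restricting to $-mK_{\mc Y}$. Choose a semistable $\mc W\to T$ dominating this model and the given one, with a morphism $\pi:\mc W\to\mc B$ to a smooth model of $\mc F$. Let $S\subset\mc W_0$ be the component corresponding to $Y$. Let $m\Theta$ be the horizontal part of the polar divisor of $\omega$. We may assume that $\mc W_0+\Theta$ has simple normal crossings. By Lemma~\ref{l4} the coefficients of $\Theta$ are at most $1$.

Let $m\Theta'$ be the pullback of a general member of $|A|$. It is the horizontal polar divisor of a second $m$-form $\omega'$, which restricts in the same way to a complement $\omega_0'$ of $Y$. Fix a small rational $\epsilon>0$ and a general ample $\QQ$-divisor $J$ on $\mc B$, and put
\[D_c=K_{\mc W}+(1-\epsilon)\Theta+\epsilon\Theta'+c\pi^*J\qquad(c\ge0).\]
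For divisible $j$, every section of $jmD_c$ has the form $\phi\,\omega^{(1-\epsilon)j}\omega'^{\epsilon j}$ with $\phi\in\mc F$. By (\ref{lc}), $\omega$ and $\omega'$ have no pole along the vertical divisors above $\mc O$. So for large $c$ the divisor $S$ is not in the stable base locus of $D_c$.

Let $c\ge0$ be minimal with this property. It is rational by (A). Let $\mc X$ be the minimal model of $D_c$, let $X$ be the transform of $S$, and write $D_c|_X=K_X+\Delta$ with $\Delta\ge0$ by adjunction. A section not vanishing along $S$ restricts to a section
\[\phi_0\,\omega_0^{(1-\epsilon)j}\omega_0'^{\,\epsilon j},\qquad\phi_0\in F^*,\]
of $jm(K_X+\Delta)$. Thus $jm\Delta$ bounds the horizontal poles of this form, and
\[V_{(1-\epsilon)j}(X,\omega_0)\cdot V_{\epsilon j}(X,\omega_0')\hookrightarrow H^0(X,jm(K_X+\Delta)).\]
The second factor is non-zero for divisible $j$, since $Y$ is positive. Therefore
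\[\vol_k(D_c|_X)\ge(1-\epsilon)^kh(Y)>0.\]

Let $\rho:\mc X\to\mc Z$ be the contraction defined by $D_c=\rho^*D$, with $D$ ample. We have $\CC(\mc Z)\subset\mc F$, and $Z=\rho(X)\subset\mc Z_0$ has dimension at least $k$. Hence $\CC(\mc Z)=\mc F$, and $Z$ is the divisor with local ring $\mc O$. On a common model of $\mc Z$ and $\mc B$, subtracting a small multiple of $J$ from $D$ leaves sections not vanishing along $Z$. So $c=0$, and
\[(1-\epsilon)^kh(Y)\le D^k\cdot Z\le D^k\cdot\mc Z_\tau=\vol_k(D_0|_{\mc W_\tau}).\]
By (\ref{base}) and the continuity of the volume on $B'$, the right side tends to $\vol(\mc W_\tau,\omega)$ as $\epsilon\to0$. As $\mc W_\tau$ dominates the given model, the result follows.
\end{proof}

\begin{pro}\label{p10}
Let $(f_t)_{t\in T}$ be a family in $\Cr_n$. Then $f_0$ crosses only finitely many walls. If it crosses the wall $Y$, then for very general $\tau$ the map $f_\tau$ crosses a wall $Y_\tau$ with $h(Y_\tau)\ge h(Y)$.
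\end{pro}
\begin{proof}
\emph{Step 1: a two-parameter family of models.} Choose a semistable $\mc W\to T$ resolving the family, with its two birational morphisms to $\PP^n\times T$. Both map the same component $S$ of $\mc W_0$ birationally to $\PP^n\times\{0\}$. Let $\mc H$, $\mc H'$ be the two pullbacks of the hyperplane class. They restrict on $S$ to $H$ and $f_0^*H$.

Let $\mc A$ be ample on $\mc W$. There is a rational $\delta>0$ such that, for $0\le\delta'\le\delta$ and $0\le s\le2(n+1)$,
\begin{equation}\label{end}
K_{\mc W}+s(\mc H+\delta'\mc A)\sim(s\mu-n-1)\mc H+E.
\end{equation}
Here $\mu=\mu(\delta')\ge1$, and $E\ge0$ is exceptional for the first morphism. We may assume the same for $\mc H'$ and the second morphism. For $u=(s_1,s_2)$ with $s_i\ge0$ and $0<s_1+s_2\le2(n+1)$ put
\[\mc M_u=s_1(\mc H+\delta\mc A)+s_2(\mc H'+\delta\mc A),\qquad D_u=K_{\mc W}+\mc M_u.\]
Near $u=0$ the divisor $D_u$ is not pseudo-effective. We apply (A) to the remaining region, using general members of the two ample classes with small coefficients.

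Let $\Omega$ be the set of $u$ such that $D_u$ is pseudo-effective and $E_u$ does not contain $S$. It is a convex rational polygon. By (\ref{end}) it contains all $u$ with $s_1+s_2\ge n+1$. The first points of $\Omega$ on the rays from the origin form a broken line $\Lambda$ joining the two axes. None of this depends on a wall.

\emph{Step 2: choice of a model.} Let $f_0$ cross $Y$. The function $\ell(u)=\lambda_Y(P_u|_S)$ is continuous and piecewise affine on $\Omega$, with rational coefficients. For small $\epsilon>0$, at the two ends of $(1+\epsilon)\Lambda$ the divisor $P_u$ is a positive multiple of $\mc H$ and of $\mc H'$ respectively, by (\ref{end}). So $\ell$ vanishes somewhere on $(1+\epsilon)\Lambda$.

The zero set of $\ell$ is a finite union of rational polytopes, and one of them meets $(1+\epsilon)\Lambda$ for arbitrarily small $\epsilon>0$. Hence $\ell$ vanishes on a rational segment $[u_0,u_1]$ with $u_0\in\Lambda$ and $u_1\in\Omega\setminus\Lambda$, whose interior lies in one open cell. Let $\mc X$ be the minimal model of this cell. It is terminal, because $\mc M_u$ is general and ample. The divisor $S$ is not contracted; let $X$ be its transform.

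The divisors $D_{u_0}|_X$ and $D_{u_1}|_X$ are semiample and balanced. The second is big. Indeed $u_1=(1+\epsilon)u'$ with $u'\in\Lambda$ and $\epsilon>0$, so on $\mc W$ the divisor $D_{u_1}$ is the sum of an ample divisor and an effective divisor not containing $S$.

Let $\rho:\mc X\to\mc Z$ be the contraction defined by $D_{u_0}$, and let $X\to Z$ be the Stein factorization of $\rho|_X$. Suppose $\dim Z=n$. Then $\rho$ is birational, and is an isomorphism at the generic point of $X$. So for small $\epsilon>0$ the divisor $P_{u_0}-\epsilon\mc M_{u_0}$ is equivalent to an effective divisor not containing $S$. This gives $(1-\epsilon)u_0\in\Omega$, a contradiction. Thus $\dim Z<n$.

\emph{Step 3: the other components.} Put $\mc R=\mc W_0-S$. For rational $\gamma$ near $0$, let $\mc M^\gamma$ be a general effective divisor in the ample class $\mc M_{u_0}-\gamma\mc R$. Then
\[K_{\mc W}+S+(1+\gamma)\mc R+\mc M^\gamma\sim_\QQ D_{u_0}.\]
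Pushing forward to $\mc X$ and restricting to $X$, we obtain $\Delta^\gamma\ge0$ with $K_X+\Delta^\gamma\sim_\QQ0$ over $Z$.

If $\gamma<0$, the pair on $\mc W$ is plt. So is the pair on $\mc X$, since $E_{u_0}\ge0$. Thus $(X,\Delta^\gamma)$ is klt. Moreover $\Delta^\gamma$ is big, since it contains the restriction of the transform of $\mc M^\gamma$. Hence $X\to Z$ is of Fano type, Proposition~\ref{p7} applies, and $\CC(Z)=F$.

Now take $\gamma>0$. Since $\mc X$ is $\QQ$-factorial and $(\mc X,\mc X_0)$ is dlt, the other components of $\mc X_0$ meet $X$ along divisors, and these have coefficient greater than $1$ in $\Delta^\gamma$. By Proposition~\ref{p7}(ii), none of them dominates $Z$.

\emph{Step 4: the wall deforms.} Let $z$ be the generic point of $\rho(X)$. The fibre $\rho^{-1}(z)$ is geometrically connected, so by Step 3 it meets no component of $\mc X_0$ other than $X$. Therefore $\mc Z_0$ coincides with $\rho(X)$ near $z$, and $\mc O=\mc O_{\mc Z,z}$ is a discrete valuation ring. As $\mc X_0$ is reduced, $t$ is a uniformizer. The family $\mc Y=\mc X\times_{\mc Z}\operatorname{Spec}\mc O$ is flat, with closed fibre $X_\eta$, and the residue field of $\mc O$ is $F$.

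The generic fibre of $\mc Y$ is a terminal, hence smooth, surface. Its anticanonical class is the transform of $\mc M_{u_0}$, which is mobile and big, hence nef and big. So $K^2\ge1$ on the generic fibre, and by flatness $K_{X_\eta}^2\ge1$. By Proposition~\ref{p7}(iii), $X_\eta=Y$. There are only finitely many possibilities for $\mc X\to\mc Z$, so the first assertion is proved.

The family $\mc Y$ is now smooth, and Proposition~\ref{p9} gives $h(Y_\tau)\ge h(Y)>0$ for very general $\tau$. Specialization embeds the Picard group of $Y_\tau$ in that of $Y$, so its rank is at most two.

On $\mc W_\tau$ the divisor $\mc M_{u_0}$ is balanced for $Y_\tau$. By (\ref{end}) and (\ref{nb}), none of the divisors $\mc H+\delta'\mc A$ and $\mc H'+\delta'\mc A$ with $0\le\delta'\le\delta$ is balanced. So the rank is two, and $\lambda_{Y_\tau}$ has opposite signs on $\mc H+\delta\mc A$ and $\mc H'+\delta\mc A$. It then has opposite signs on $\mc H$ and $\mc H'$. That is, $f_\tau$ crosses $Y_\tau$.
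\end{proof}

\section{Twists and large heights}

\begin{pro}\label{p11}
There are walls of arbitrarily large height.
\end{pro}
\begin{proof}
We bound the height of an isotrivial structure, and then deform it to a wall. Let $Y^\circ\subset\PP(1,1,2,3)$ be the complex surface
\[z^2=y^3+x_0^2x_1^2y+x_0^6+x_1^6.\]
The discriminant $4x_0^6x_1^6+27(x_0^6+x_1^6)^2$ has twelve simple roots. So $Y^\circ$ is a smooth del Pezzo surface of degree one without cuspidal anticanonical curves.

Let $\zeta$ be a primitive cube root of unity and $g(x_0,x_1,y,z)=(x_0,\zeta x_1,\zeta y,z)$. This automorphism has five fixed points, all on the smooth anticanonical curves $x_0=0$ and $x_1=0$. By the Lefschetz formula its trace on $K^\perp=E_8$ is $2$. The elements of order three and trace two in $W(E_8)$ form one conjugacy class \cite{Ca}, that of $(123)(456)\in\mathfrak S_8$. Hence $Y^\circ$ has a $g$-equivariant contraction to $\PP^2$.

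Let $F=\CC(\PP^k)$. Let $\Gamma\subset\PP^k$ be a smooth hypersurface of degree $3e$ with $e>k+1$, and let $\tilde F/F$ be the cyclic cubic extension branched along $\Gamma$. Let $Y_0$ be the twist of $Y^\circ$ by $g$ and $\tilde F/F$, and put $L_0=F(Y_0)$. We claim that
\begin{equation}\label{ht}
h(Y_0)\ge(e-k-1)^k.
\end{equation}

Let $\omega$ be a complement and an $m$-form. Over $\tilde F$ its polar divisor is defined by $s=\sum\psi_is_i$, where the $s_i$ form a $g$-eigenbasis of $H^0(Y^\circ,-mK)$ and $\psi_i\in\tilde F$. We may assume that one $\psi_i$ equals $1$. Then $s^3$ is invariant. For $j$ divisible by $3$ and
\[0\ne\eta\in H^0\bigl(\PP^k,\,jm(K+\tfrac13\Gamma)\bigr),\]
the form $\theta=s^{-j}\otimes\eta$ lies in $F\omega^j$. It suffices to show that $a_\theta(v)\ge1$ for every vertical divisorial valuation $v$ of $L_0$.

Let $w$ be the valuation of $F$ below $v$, and let $i\ge1$ be the ramification index of $v$ over $w$. Extend $v$ to $\tilde F(Y^\circ)$, with values in $\frac13\mathbb Z$. This does not change log discrepancies. Let $\tilde{\mc O}$ be the induced valuation ring of $\tilde F$. Let $\psi$ be a coefficient $\psi_i$ of least valuation, so that $v(\psi)\le0$. On $Y^\circ\times\operatorname{Spec}\tilde{\mc O}$, the divisor $\Theta=\frac1m\operatorname{div}(s/\psi)$ does not contain the closed fibre. Let $a(v)$ be the log discrepancy of $v$ for the sum of $\Theta$ and the closed fibre. Then $a(v)\ge0$ by (\ref{lc}), and
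\[a_\theta(v)\ge i\,a_\eta(w)+a(v).\]
Since $\Gamma$ is smooth, $a_\eta(w)\ge1$ unless $w$ is a component of $\Gamma$, in which case $a_\eta(w)\ge\frac23$.

So we may assume that $w$ is a component of $\Gamma$ and that $i=1$. Then $\tilde F(Y^\circ)/L_0$ is totally ramified at $v$, and $g$ acts trivially on the residue field. Hence the centre of $v$ on $Y^\circ$ is one of the five fixed points, say $p$. By Lemma~\ref{l4}, the restriction of $\Theta$ to the closed fibre has multiplicity at most $1$ at $p$. By inversion of adjunction, the pair stays log canonical near $p$ after adding $C\times\operatorname{Spec}\tilde{\mc O}$, where $C$ is a smooth curve through $p$ with general tangent. Therefore $a(v)\ge v(C)\ge\frac13$. This proves (\ref{ht}).

The surface $Y_0$ contracts to a form of $\PP^2$. This form is $\PP^2_F$, since the base point of $|-K_{Y_0}|$ is rational. In suitable affine coordinates the centre of the blow-up is $\{P(x)=0,\ y=Q(x)\}$, with $P,Q\in F[x]$ and $P$ monic of degree $8$. Replace $P$ by
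\[P_t=(1-t)P+t(x^8-z_1),\]
where $z_1$ is an affine coordinate on $\PP^k$. The blow-up is a smooth family over $F[t]_{(t)}$.

For very general $\tau$ the polynomial $P_\tau$ is irreducible over $F$, because a factorization of the geometric generic member would specialize to one of $P_1$. So $Y_\tau$ has Picard rank two, and its function field is rational over $\CC$. By Proposition~\ref{p9} it is a wall of height at least $(e-k-1)^k$.
\end{proof}

\section{Final proofs and examples}

\begin{proof}[Proof of Theorem~\ref{t1}]
The Bertini involution of a wall $Y$ is an element of $\Cr_n$ which acts on $K_Y^\perp$ by $-1$. It therefore crosses $Y$, and by Proposition~\ref{p11} each $G_N$ is a proper subgroup. By Proposition~\ref{p10}, applied to a constant family, every $f$ crosses finitely many walls. So the $G_N$ cover $\Cr_n$.

(i) Join a given parameter to a very general one by an irreducible curve, normalize the curve, and apply Proposition~\ref{p10}.

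(ii) By Proposition~\ref{p8} only the determinantal maps remain. They form an irreducible family, so by (i) it suffices to treat a general one $f$. Its graph is a smooth complete intersection of $n$ divisors of type $(1,1)$ in $\PP^n\times\PP^n$. It has Picard rank two, and both projections are divisorial contractions. Hence every divisor on it has Iitaka dimension $-\infty$, $0$ or $n$. By (\ref{nb}), no divisor between $H$ and $f^*H$ is balanced for any wall.

(iii) The maps of degree at most $d$ are the members of finitely many irreducible families \cite[\S2]{BF}. The very general members of each family are conjugate, so they lie in a single $G_N$. Now apply (i).
\end{proof}

For Theorem~\ref{t2} we must pass from very general to general parameters. When $n=3$, we have $F=\CC(x)$ for every wall, by L\"uroth's theorem.

\begin{lem}\label{l12}
Let $(Y_t)_{t\in T}$ be an algebraic family of del Pezzo structures over $\CC(x)$, with $T$ an irreducible variety. Let $h_0$ be the height of the very general member. Then $h(Y_t)\ge h_0$ on a dense open subset of $T$.
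\end{lem}
\begin{proof}
For $b\in\PP^1$ let $x_b$ be a local parameter. For a complement $\omega$ which is an $m$-form, (\ref{base}) gives
\[\vol(\omega)=\max\Bigl(0,\sum_bc_b\Bigr),\qquad c_b=\inf_{v\text{ above }b}\frac{v(\omega)}{m\,v(x_b)}.\]

After shrinking $T$ there is a monic $\delta\in\mc O(T)[x]$ with the following property. Over $U=\{\delta\ne0\}\subset\mathbb A^1\times T$ the $Y_t$ form a smooth family $\mc Y$ without cuspidal anticanonical curves, and there are sections $s_0,\dots,s_l$ of $-mK_{\mc Y/U}$ which give a basis on every fibre. Up to a factor in $F$,
\[\omega=\Bigl(\sum\psi_is_i\Bigr)^{-1}dx^m,\]
where the $\psi_i\in\CC[x]$ have no common root. Let $e$ be their maximal degree. By (\ref{lc}), $c_b=0$ for $(b,t)\in U$. We claim that there is a constant $C$, independent of $t$ and $\psi$, such that
\begin{equation}\label{bd}
c_b\ge-C\ \text{ at the roots of }\delta,\qquad c_\infty\ge e/m-C.
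\end{equation}

Near $b$, the map $x\mapsto(\psi(x),x,t)$ is an arc in $\PP^l\times\PP^1\times T$. By Noetherian induction it is enough to treat the arcs which lie in a given irreducible closed subvariety $Q$ and meet a suitable dense open subset of $Q$.

By \cite[Thm.~2.1]{AK} there are a projective birational morphism $Q'\to Q$ and a projective toroidal morphism $\mc W\to Q'$ whose generic fibre dominates that of the pullback of $\mc Y$. We may assume that the boundary contains the divisor of $\theta=(\sum\psi_is_i)^{-1}$ and the preimage of the complement of $U$. Regard $\theta$ as a rational section of the $m$-th power of the relative log canonical bundle, twisted by $\mc O_{\PP^l}(-1)$.

Over $U$ this section has no pole, by Lemma~\ref{l4} and inversion of adjunction along the boundary of $Q'$. So its poles are bounded by a fixed multiple of the pullback of $\{\delta=0\}+\{x=\infty\}$.

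An arc meeting the interior of $Q'$ lifts to $Q'$. The morphism $\mc W\to Q'$ is log smooth. Its base change to the arc is again log smooth, and the relative log canonical bundle commutes with base change \cite{Kat}. A regular log pluricanonical form has non-negative log discrepancies. Since the order of $\delta$ at $b$ is at most $\deg\delta$, we get $a_\omega(v)\ge-C'v(x_b)$ for all $v$ above a finite $b$, with $C'$ uniform. At infinity we first divide the $\psi_i$ by $x^e$, which accounts for the term $e/m$. This proves (\ref{bd}).

By (\ref{bd}), $\vol(\omega)\ge h_0$ whenever $e$ exceeds a fixed bound. The remaining pairs $(t,\psi)$ form a scheme of finite type, on which $\vol(\omega)$ is a constructible function. To see this, take a log resolution of $\operatorname{div}\omega$ and of the fibres above $\infty$ and the roots of $\delta$. Replacing $v$ by the monomial valuation with the same values on the components of this divisor, and then making it primitive, does not increase $(a_\omega(v)-1)/v(x_b)$. So $c_b$ depends only on the multiplicities and incidences of the components. After a finite stratification the resolution can be made in families, and these data are constant.

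On the strata which dominate $T$ the volume is at least $h_0$. The other strata lie above a proper closed subset of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Given a family, let $T$ be an irreducible component of the closure of $\{t:f_t\in G_N\}$. By Theorem~\ref{t1}(i) it suffices to show that the very general member over $T$ lies in $G_N$.

If it does not, it crosses a wall of height $h_0>N$. Spread this wall out over a variety generically finite over $T$. On a dense open set, the Galois action on the $(-1)$-curves and the classes of $H$ and $f_t^*H$ are constant. Hence so are the Picard rank and the two signs. By Lemma~\ref{l12} the height is at least $h_0$ on a smaller dense open set. So $f_t\notin G_N$ on a dense open subset of $T$, contrary to the choice of $T$.
\end{proof}

Corollary~\ref{c3} follows from Theorems~\ref{t1} and~\ref{t2}, since compact subsets of $\Cr_3$ have bounded degree \cite[\S5]{BF}.

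\begin{exe}\label{ex1}
Specialization enlarges the group generated by the quadratic maps. The construction is in the spirit of \cite{EP}. Let $n\ge3$, use affine coordinates $(x,y)=(x_1,\dots,x_{n-1},y)$, and let $p\in\CC[x]$ be irreducible and involve $x_1$. Put
\[a_t(x,y)=(x,\ p(x)+ty),\qquad b_t(x,y)=(x_1+t/y,\ x_2,\dots,x_{n-1},\ y).\]
The map $b_t$ is quadratic. For $t\ne0$ the map $a_t$ is a product of affine and quadratic maps, by Derksen's theorem \cite[\S5.2]{Es}. The family $a_t^{-1}b_ta_t$ extends to $t=0$, with value
\[(x,y)\mapsto\Bigl(x,\ y-\frac1p\frac{\partial p}{\partial x_1}\Bigr).\]
This map contracts the hypersurface $p=0$, for arbitrary $p$. So the birational types of the contracted hypersurfaces, which are the invariants used by Hudson and Pan, give no bound after specialization.
\end{exe}

\begin{exe}
Let $Y$ be a del Pezzo structure obtained by blowing up, in $\PP^2$ over $\CC(\PP^k)$, a point of degree $8$ on a cubic $s=0$ with constant coefficients. Let $W$ be an adapted model dominating $\PP^2\times\PP^k$. For the complement $\omega=s^{-m}\otimes\eta$, a non-zero element of $V_j(W,\omega)$ would give a regular pluricanonical form on $\PP^k$. So $h(Y)=0$. For $n=3$ the curve blown up can nevertheless have arbitrarily large genus. Thus the height is not controlled by the genus, which is the invariant of Bertini links used in \cite{BY}.
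\end{exe}

\end{document}
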